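\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Rmk}{Remark}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Ex}{Example}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Curvature and cutoff for the hard-core model]{Ollivier-Ricci curvature and cutoff for the hard-core model up to the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_t$ be the Glauber dynamics of the hard-core model on a graph of maximum degree $\Delta\geq3$, at any fugacity below the uniqueness threshold $\lambda_c(\Delta)$. Assuming only that the graph has a bounded number of short odd cycles, we show that
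\begin{equation*}
\kappa[t]\geq 1-Ce^{-ct}\qquad\text{and}\qquad \tmix(\varepsilon)-\tmix(1-\varepsilon)\leq C(\varepsilon),
\end{equation*}
with constants independent of the size of the graph. Here $\kappa[t]$ is the Ollivier-Ricci curvature of $P_t$ in the Hamming metric. In particular, for every degree and in the entire tree uniqueness regime, the dynamics has cutoff with a bounded window on all bipartite graphs, on all graphs of large girth, and on random regular graphs. In much of this regime the curvature is negative for small $t$. Following the neighborhood graph method of Bauer-Jost-Liu, we pass to large $t$, where a multiscale argument turns an equilibrium bound for the curvature into one that holds at every configuration.
\end{abstract}
\maketitle

\section{Introduction}
This paper uses the curvature of Markov chains to show that the Glauber dynamics of the hard-core model reaches equilibrium abruptly. The hard-core model on a graph $G$ with $n$ vertices gives each independent set $\sigma$ a probability proportional to $\lambda^{|\sigma|}$, and the dynamics resamples each vertex at rate one. On graphs of maximum degree $\Delta$, its behavior is governed by the uniqueness threshold of the regular tree,
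$$\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}.$$
For $\lambda<\lambda_c(\Delta)$ the mixing time has order $\log n$, by the work of Weitz \cite{W}, Anari-Liu-Oveis Gharan \cite{ALO}, Chen-Liu-Vigoda \cite{CLV1,CLV2} and Hayes-Sinclair \cite{HS}. Just above $\lambda_c(\Delta)$ it is exponentially large on random regular bipartite graphs, see Mossel-Weitz-Wormald \cite{MWW}. A finer question is whether, for all $\lambda<\lambda_c(\Delta)$, there is \emph{cutoff}, that is, whether the distance to equilibrium falls from near $1$ to near $0$ in a window that is negligible compared to the mixing time. This is the hard-core counterpart of a conjecture of Peres for the Ising model, recorded in Levin-Luczak-Peres \cite{LLP}.

The earlier answers restrict either the growth of the graph or the strength of the interaction. Lubetzky-Sly \cite{LS1,LS2} proved cutoff for spin systems, among them the hard-core model, under mixing assumptions on lattices and on graphs of subexponential growth. That method does not apply when balls grow exponentially. Information percolation, see Lubetzky-Sly \cite{LS3}, treats the Ising model on arbitrary graphs, but at very high temperature. Salez \cite{Sa} related cutoff to non-negative curvature. Recently Pedrotti-Salez \cite{PS} bounded the window by the inverse of the Bakry-\'Emery curvature, and together with the estimates of Pedrotti \cite{Pe} this gives cutoff for the hard-core model on all graphs of bounded degree at small fugacity. Such infinitesimal conditions are restrictive. On a cubic bipartite graph, for instance, the Ollivier-Ricci curvature \cite{Oll} at small times is negative as soon as $\lambda>1/2$, whereas $\lambda_c(3)=4$.

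A way around negative curvature was found by Bauer-Jost-Liu \cite{BJL} in their work on eigenvalues. They replace a graph by its neighborhood graph, which encodes $t$ steps of the random walk. The curvature of the neighborhood graph becomes positive for large $t$, and factors that are subexponential in $t$ do no harm. We apply this idea to the graph of independent sets. The difficulty is that $t$ must not depend on $n$. We show that for every $\lambda<\lambda_c(\Delta)$ there is a length $g$ such that, if boundedly many vertices of $G$ lie on odd cycles of length at most $g$, then the curvature at time $t$ satisfies
\begin{equation}\label{main1}
\kappa[t]\geq 1-Ce^{-ct},\qquad\forall\, t\geq0.
\end{equation}
From a matrix form of this estimate we deduce that, for every initial state $\sigma$, the time $t_\sigma(\varepsilon)$ needed to come within total variation distance $\varepsilon$ of equilibrium satisfies
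\begin{equation}\label{main2}
t_\sigma(\varepsilon)-t_\sigma(1-\varepsilon)\leq C(\varepsilon),\qquad\forall\,\varepsilon\in(0,1/2).
\end{equation}
These are Theorems \ref{Tcurv} and \ref{Tcut}. They settle the cutoff question, for every $\Delta\geq3$ and every $\lambda<\lambda_c(\Delta)$, on all bipartite graphs, on all graphs of large girth and on random regular graphs. No assumption on growth or symmetry is made. Graphs with many short odd cycles are not covered, and we do not identify the location of the cutoff.

The closest precedent for \eqref{main1} is the work of Efthymiou-Hayes-\v{S}tefankovi\v{c}-Vigoda-Yin \cite{EHSVY}. For large degree and girth at least $7$, they obtain a contracting coupling near the threshold after a burn-in period, using concentration in large neighborhoods. For small degree a different mechanism is needed. On a bipartite graph, the equilibrium average of the curvature at time $T$ is easily seen to be close to $1$. However, a disagreement between two coupled chains can follow exponentially many paths, and it may multiply along those where the environment is atypical. We show that being atypical at scale $T$ along a path forces an unlikely event for the updates in a shell around the path. Different scales use disjoint shells, so the probabilities multiply, and finitely many scales outweigh the number of paths. To pass from \eqref{main1} to \eqref{main2}, we prove a gradient estimate with a constant prefactor. The usefulness of such estimates in negative curvature was pointed out in \cite[Remark 1]{PS}, and our last step is a variant of the argument of that paper.

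\section{The hard-core dynamics, its neighborhood graphs, and Ollivier-Ricci curvature}
We fix $\Delta\geq3$ and $0<\lambda<\lambda_c(\Delta)$, and put
$$d:=\Delta+1,\qquad p:=\frac{\lambda}{1+\lambda},\qquad q:=1-p.$$
All graphs $G=(V,E)$ are finite and simple with maximum degree at most $\Delta$. They need not be connected. The closed ball $B(v,r)$ has at most $d^r$ vertices, $N[v]:=B(v,1)$, $G[U]$ is the subgraph induced by $U\subseteq V$, and $A$ is the adjacency matrix. Constants $C,c>0$ may change from line to line. Until the end of Section \ref{S3} they depend only on $\Delta$ and $\lambda$, and so does the meaning of ``large''. For a nonnegative matrix $K$, we write $\|K\|$ for the largest of its row sums and column sums. This norm is submultiplicative and dominates the operator norm on $\ell^2$. Inequalities between matrices are entrywise.

\subsection{The Glauber dynamics and its equilibrium}
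Let $\Omega$ be the set of independent sets of $G$, and let $\pi(\sigma)\propto\lambda^{|\sigma|}$. A vertex $v$ is \emph{free} in $\sigma$ if $\sigma\cap N[v]=\emptyset$.

\begin{Def}
Every vertex carries a Poisson clock of rate $1$. Each ring is marked as a birth with probability $p$ and as a death with probability $q$. At a birth the vertex is added if it is free, and at a death it is removed if it is present. The resulting process started from $\sigma$ is the Glauber dynamics $X_t^\sigma$. Its semigroup is $P_t=e^{tL}$.
\end{Def}

We use the same marked rings for all initial states. The measure $\pi$ is reversible. We put
$$t_\sigma(\varepsilon):=\inf\{t:\|P_t(\sigma,\cdot)-\pi\|_{TV}\leq\varepsilon\},\qquad\tmix(\varepsilon):=\max_\sigma t_\sigma(\varepsilon),$$
and we define the influence of $v$ on $u$ by
$$I(v,u):=|\pi(u\in\sigma\mid v\in\sigma)-\pi(u\in\sigma\mid v\notin\sigma)|.$$
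The assumption $\lambda<\lambda_c(\Delta)$ enters only through the following known facts.

\begin{Thm}[Weitz \cite{W}, Chen-Liu-Vigoda \cite{CLV1,CLV2}]\label{Tknown}
For every graph $G$ the following holds.
\begin{itemize}
\item[(i)] The conditional probabilities of $\{v\in\sigma\}$ given two feasible configurations on a set at distance at least $r$ from $v$ differ by at most $Ce^{-cr}$.
\item[(ii)] $\sum_uI(v,u)\leq C$ for every $v$.
\item[(iii)] $\mathrm{Ent}_\pi(f^2)\leq -C\pi[fLf]$ for every $f:\Omega\to\mathbb{R}$.
\end{itemize}
\end{Thm}

Part (i) is the strong spatial mixing of \cite{W}, and (ii) is from \cite{CLV1}. Part (iii) is the approximate tensorization of entropy of \cite{CLV2}, combined with the log-Sobolev inequality on two points. By the standard consequences of (iii), see Diaconis--Saloff-Coste \cite{DS}, there is a constant $\rho>0$ such that the spectral gap is at least $\rho$, relative entropy decays at least like $e^{-\rho t}$, and
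\begin{equation}\label{hyper}
\|P_sf\|_{L^r(\pi)}\leq\|f\|_{L^\beta(\pi)}\qquad\text{for }\beta>1,\ r=1+(\beta-1)e^{\rho s}.
\end{equation}

Let $L^v$ and $P^v_t$ be the generator and the semigroup of the dynamics on $G[V\setminus N[v]]$. Its states are the configurations in which $v$ is free. Let $n_v(\sigma)\leq d$ be the number of free vertices in $N[v]$. If $f$ vanishes where $v$ is not free, then
\begin{equation}\label{Lv}
L^vf=Lf+pn_vf\qquad\text{where $v$ is free}.
\end{equation}
In particular, $P^v_sf\leq e^{ds}P_sf$ for all $f\geq0$.

\begin{Lem}\label{Lratio}
If $v$ is free in $\sigma$ and $t\geq1$, then
$$C^{-1}P_t(\sigma,\cdot)\leq P_t(\sigma+v,\cdot)\leq CP_t(\sigma,\cdot).$$
\end{Lem}
\begin{proof}
Let $f\geq0$. Conditioning on the first death at $v$, we get
\begin{equation}\label{death}
P_tf(\sigma+v)=\int_0^tqe^{-qs}P_s^vP_{t-s}f(\sigma)\,ds+e^{-qt}P_t^v[f(\cdot+v)](\sigma).
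\end{equation}
The integral is at most $e^{dt}P_tf(\sigma)$. The event that the only ring in $N[v]$ up to time $t$ is a birth at $v$ shows that $P_tf(\sigma)\geq pte^{-dt}P_t^v[f(\cdot+v)](\sigma)$. This gives the upper bound, with some constant $C_1$, for $t\in[1/2,1]$. By the semigroup property it holds for all $t\geq1/2$.

For the lower bound we may take $t=1$. Where $v$ is free, the function $h=P_{1-s}f$ with $s\leq1/2$ satisfies
$$(L-L^v)h=p\sum_{w\in N[v]\text{ free}}(h(\cdot+w)-h)\leq dC_1h.$$
For $\eta\leq1/2$, Duhamel's formula therefore gives
$$P_1f-P^v_\eta P_{1-\eta}f=\int_0^\eta P_s^v(L-L^v)P_{1-s}f\,ds\leq\eta\, dC_1e^dP_1f.$$
Choose $\eta$ so that the last coefficient is $1/2$. Then $P_1f\leq2P^v_\eta P_{1-\eta}f\leq2e^dP_s^vP_{1-s}f$ for all $s\leq\eta$. We insert this into \eqref{death}.
\end{proof}

\subsection{Neighborhood graphs and their curvature}
We regard $\Omega$ as a graph in which $\sigma$ is joined to $\sigma+v$. Its edge set is $\mathcal{E}=\{(\sigma,v):v\text{ is free in }\sigma\}$, and its metric is the Hamming distance $|\sigma\sd\sigma'|$.

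\begin{Def}
The neighborhood graph of order $t$ has vertex set $\Omega$ and weights $\pi(\sigma)P_t(\sigma,\sigma')$. Its Ollivier-Ricci curvature is
$$\kappa[t]:=1-\max_{(\sigma,v)\in\mathcal{E}}W_1\big(P_t(\sigma,\cdot),P_t(\sigma+v,\cdot)\big),$$
where $W_1$ is the transportation distance for the Hamming metric.
\end{Def}

In contrast to \cite{BJL}, we keep the original metric, since in continuous time all neighborhood graphs are complete.

We put $D_vf(\sigma):=f(\sigma+v)-f(\sigma)$ and view $Df$ as a function on $\mathcal{E}$. Functions on $\mathcal{E}$ are extended by zero to $\Omega\times V$. Comparing the transitions from $\sigma+v$ with those from $\sigma$, one finds
\begin{equation}\label{comm}
D_vLf=(L^v-1)D_vf-p\sum_{w\sim v}D_wf\qquad\text{where $v$ is free}.
\end{equation}
Related identities underlie the Bochner method for spectral gaps, see Boudou-Caputo-Dai Pra-Posta \cite{BCDP} and G\"obel et al.\ \cite{GJM}. We change the sign of the last term and define, for functions $F$ on $\mathcal{E}$,
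$$\mathcal{L}F(\cdot,v):=(L^v-1)F(\cdot,v)+p\sum_{w\sim v}F(\cdot,w),\qquad Q_t:=e^{t\mathcal{L}}.$$
The kernel $Q_t$ is nonnegative, and \eqref{comm} gives
\begin{equation}\label{dom}
|D_vP_tf|\leq Q_t|Df|(\cdot,v).
\end{equation}
Let $\one_u(\sigma,v):=\one\{v=u\}$. Our basic quantities are
$$k_t(\sigma;v,u):=Q_t\one_u(\sigma,v),\qquad K_t(v,u):=\max_\sigma k_t(\sigma;v,u).$$
The semigroup property gives $K_{s+t}\leq K_sK_t$. The next lemma is the path coupling argument of Bubley-Dyer \cite{BD}.

\begin{Lem}\label{Lpath}
For $(\sigma,v)\in\mathcal{E}$ we have $\E|X_t^\sigma\sd X_t^{\sigma+v}|\leq\sum_uk_t(\sigma;v,u)$. In particular, $\kappa[t]\geq1-\|K_t\|$.
\end{Lem}
\begin{proof}
Call the left side $\varphi_t(\sigma,v)$ and consider the first ring. A ring outside $N[v]$ acts in the same way on both copies, and a ring at $v$ makes them equal. A birth at a free neighbor $w$ produces the pair $(\sigma+w,\sigma+v)$, whose expected distance is at most $\varphi_t(\sigma,w)+\varphi_t(\sigma,v)$. Other rings have no effect. Hence $\partial_t\varphi_t\leq\mathcal{L}\varphi_t$, and so $\varphi_t\leq Q_t1$.
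\end{proof}

\subsection{The curvature as seen by a moving particle}
We use a random walk representation in the spirit of Helffer-Sj\"ostrand \cite{HSj}. Let $\xi$ be a walk on $G$, started at $v$ and independent of $X=X^\sigma$, that crosses each incident edge at rate $p$. By \eqref{Lv} and the Feynman-Kac formula,
\begin{equation}\label{FK}
Q_tF(\sigma,v)=\E[\mathcal{W}_tF(X_t,\xi_t)],
\end{equation}
where
$$\mathcal{W}_t:=\one\{\xi_s\text{ is free in }X_s\ \forall s\leq t\}\exp\int_0^t\big(p\deg\xi_s+pn_{\xi_s}(X_s)-1\big)\,ds.$$
We have
\begin{equation}\label{Wbar}
\mathcal{W}_t\leq\overline{\mathcal{W}}_t:=\exp\int_0^t(p\deg\xi_s+d)\,ds\leq e^{2dt},
\end{equation}
and $\overline{\mathcal{W}}_t$ depends only on $\xi$. Paths with $j$ jumps contribute at most $e^{dt}t^jA^j(v,u)/j!$ to $\E[\overline{\mathcal{W}}_t;\xi_t=u]$. With $A_t:=e^{dt}e^{tA}$, we therefore have for every $f\geq0$ on $\Omega$
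\begin{equation}\label{crude}
Q_t(f\one_u)(\sigma,v)\leq A_t(v,u)P_tf(\sigma),\qquad\|A_t\|\leq e^{2dt}.
\end{equation}

A \emph{chain} of length $r$ is a self-avoiding path with $r$ vertices whose clocks ring at increasing times in $[0,T]$. A given path is a chain with probability at most $T^r/r!$. Suppose that two evolutions agree on a set $U$ at time $0$ and use the same rings in $U$. Tracing a disagreement backwards in time, we see that they can differ at $y\in U$ before time $T$ only if a chain leads from a neighbor of $V\setminus U$ to $y$. For integers $R\geq2$ we put
$$\theta(T,R):=8e^{2dT}\big(ed^5T/R\big)^R.$$

\begin{Lem}\label{Lloc}
Let $(\sigma,v)\in\mathcal{E}$, $U=B(v,3R)$ and $\theta=\theta(T,R)$.
\begin{itemize}
\item[(i)] $\sum_{u\notin B(v,R)}A_T(v,u)\leq\theta$.
\item[(ii)] $\sum_u|k_T(\sigma;v,u)-k_T^{G[U]}(\sigma\cap U;v,u)|\leq\theta$.
\item[(iii)] If $0\leq f\leq1$ depends only on the configuration outside $B(v,4R)$, then
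$$\sum_u|Q_T(f\one_u)(\sigma,v)-k_T(\sigma;v,u)P_Tf(\sigma)|\leq\theta.$$
\end{itemize}
Part (iii) remains true if $\xi$ is killed on a given set of vertices.
\end{Lem}
\begin{proof}
The sum in (i) is at most $e^{dT}\sum_{j>R}(dT)^j/j!\leq\theta$.

Let $\mathcal{G}$ be the event that $\xi$ makes at most $R$ jumps and that no chain of length $R$ starts in $B(v,4R)$. Then $\Prob(\mathcal{G}^c)\leq2(ed^5T/R)^R$. Let $X^{\mathrm{in}}$ and $X^{\mathrm{out}}$ be the dynamics on $G[U]$ and $G[V\setminus U]$, started from the restrictions of $\sigma$. Let $\mathcal{W}'$ be the weight computed from $X^{\mathrm{in}}$ if $\xi$ makes at most $R$ jumps, and $0$ otherwise.

On $\mathcal{G}$, the process $X$ agrees with $X^{\mathrm{in}}$ on $B(v,2R)\supseteq B(v,R+2)$, and with $X^{\mathrm{out}}$ outside $B(v,4R)$. Hence $\mathcal{W}_T=\mathcal{W}'$ and $f(X_T)=f(X_T^{\mathrm{out}})$ on $\mathcal{G}$. Both terms in (ii) are thus within $\theta/4$ of $\E[\mathcal{W}';\xi_T=u]$, in the $\ell^1$ norm over $u$. For (iii), note that $X^{\mathrm{out}}$ is independent of $(\mathcal{W}',\xi)$. The two terms are therefore within $\theta/4$ and $\theta/2$ of $\E[\mathcal{W}';\xi_T=u]\,\E f(X_T^{\mathrm{out}})$. Killing only multiplies the weights by an indicator function of $\xi$.
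\end{proof}

\section{Estimates for the curvature on bipartite graphs}\label{S3}
In this section $G$ is bipartite, with classes $V_+$ and $V_-$. Our aim is the following estimate.

\begin{Thm}\label{Tbip}
On every bipartite graph, $\|K_t\|\leq Ce^{-ct}$ for all $t\geq0$.
\end{Thm}

Put $\mathrm{s}_u:=\pm1$ for $u\in V_\pm$, and $x_u(\sigma):=\mathrm{s}_u\one\{u\in\sigma\}$. We write $\sigma\preceq\sigma'$ if $x_u(\sigma)\leq x_u(\sigma')$ for all $u$. Every marked ring preserves this order, and its extreme elements are the configurations $V_-$ and $V_+$. Moreover, multiplying \eqref{comm} by $\mathrm{s}_v$ reverses the sign of its last term, so that
\begin{equation}\label{exact}
k_t(\sigma;v,u)=\mathrm{s}_vD_vP_tx_u(\sigma).
\end{equation}

\begin{Ex}
The function $\sum_ux_u$ is $1$-Lipschitz. By \eqref{exact} and Lemma \ref{Lpath}, the transportation distance along the edge $(\sigma,v)$ therefore equals $Q_t1(\sigma,v)$. If $\sigma=\emptyset$ and $v$ has degree $\Delta$, its derivative at $t=0$ is $p\Delta-1$. Thus $\kappa[t]<0$ for small $t>0$ whenever $\lambda>1/(\Delta-1)$.
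\end{Ex}

We begin with the equilibrium average $\overline K_t(v,u):=\pi[k_t(\cdot;v,u)]$.

\begin{Lem}\label{Leq}
There is a constant $\alpha\in(0,1]$ such that $\|\overline K_t\|\leq Ce^{-\alpha t}$.
\end{Lem}
\begin{proof}
We first bound the tail of the influences by the method of Simon \cite{Si}. Let $\iota(R)$ be the supremum of $\sum_{u\notin B(v,R)}I(v,u)$ over all bipartite graphs and all $v$. By Theorem \ref{Tknown} (ii), there is a constant $r_0$ such that some sphere $S$ around $v$, of radius between $1$ and $r_0$, satisfies $\sum_{y\in S}I(v,y)\leq1/2$. The laws $\pi(\cdot\mid v\in\sigma)$ and $\pi(\cdot\mid v\notin\sigma)$ are stochastically ordered, because the dynamics with $v$ frozen preserves the order. They can therefore be coupled with at most $1/2$ expected disagreements on $S$. Since $S$ is an independent set, we can remove these disagreements one at a time. Each step changes the marginals outside $B(v,R)$ by at most $\iota(R-r_0)$ in total, since conditioning on the rest of $S$ amounts to passing to an induced subgraph. Hence $\iota(R)\leq\iota(R-r_0)/2$ for $R\geq r_0$, and $\iota(R)\leq Ce^{-cR}$.

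Now let $c_t(v,u):=\Cov_\pi(x_v,P_tx_u)$, which is symmetric. We have $-\pi[fLh]=p\sum_w\pi[D_wfD_wh]$, so \eqref{exact} gives $\partial_tc_t=-p\overline K_t$. Next, $Q_sF(\cdot,v)\geq e^{-s}P_s^vF(\cdot,v)$ for $F\geq0$, and the restriction of $\pi$ to $\{v\text{ is free}\}$ is invariant under $P^v_s$. Hence $\overline K_{t+s}\geq e^{-s}\overline K_t$, and
$$p\overline K_t(v,u)\leq p\int_t^\infty\overline K_s(v,u)\,ds=c_t(v,u)\leq\min\{I(v,u),e^{-\rho t}\}.$$
Here we used $c_t\leq c_0\leq I$ and the spectral gap. It follows that $p\|\overline K_t\|\leq\|c_t\|\leq d^Re^{-\rho t}+\iota(R)$. We take $R=\lfloor\rho t/(2\log d)\rfloor$.
\end{proof}

Hypercontractivity makes this bound stable under a large number of changes of the configuration. In the next two lemmas we take $R=\lceil e^2d^6T\rceil$, so that $d^R\theta(T,R)\leq e^{-T}$ for $T\geq1$.

\begin{Lem}\label{Lrob}
There is a constant $\epsilon\in(0,1)$ such that for all large $T$ there is a matrix $H_T$ with $\|H_T\|\leq e^{-\alpha T/2}$ and the following property. Call $\sigma$ \emph{$(T,v)$-bad} if $k_T(\sigma;v,u)>H_T(v,u)$ for some $u$. Then, for every $v$,
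$$\pi\big\{\zeta:\ |(\zeta\sd\sigma)\cap B(v,3R)|\leq e^{\epsilon T}\text{ for some $(T,v)$-bad }\sigma\big\}\leq e^{-T}.$$
\end{Lem}
\begin{proof}
Let $\beta>1$, $s=\eta T$ and $r=1+(\beta-1)e^{\rho s}$, and put $M(v,u):=\|k_T(\cdot;v,u)\|_{L^r(\pi)}$. By \eqref{crude},
$$k_T(\cdot;v,u)\leq\sum_wA_s(v,w)P_sk_{T-s}(\cdot;w,u)\qquad\text{and}\qquad k_{T-s}\leq A_T.$$
Hence \eqref{hyper} yields
$$M(v,u)\leq\sum_wA_s(v,w)\,\overline K_{T-s}(w,u)^{1/\beta}A_T(w,u)^{1-1/\beta}.$$
By H\"older's inequality, $\|M\|\leq e^{2ds}\|\overline K_{T-s}\|^{1/\beta}e^{2dT(1-1/\beta)}$. By Lemma \ref{Leq}, we can fix $\beta$ close to $1$ and $\eta<\min\{1,1/\rho\}$ small such that $\|M\|\leq e^{-2\alpha T/3}$ for large $T$. Put $\epsilon:=\rho\eta/2$ and
$$H_T(v,u):=\begin{cases}eM(v,u)+2\theta(T,R),&\text{if }u\in B(v,R),\\ A_T(v,u),&\text{otherwise.}\end{cases}$$
Lemma \ref{Lloc} (i) gives $\|H_T\|\leq e\|M\|+3e^{-T}\leq e^{-\alpha T/2}$ for large $T$.

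By Markov's inequality, the set
$$\mathcal{A}:=\{\zeta':k_T(\zeta';v,u)>eM(v,u)\text{ for some }u\in B(v,R)\}$$
has $\pi(\mathcal{A})\leq d^Re^{-r}$. Let $\zeta$ and $\sigma$ be as in the statement. We replace $\zeta$ by $\sigma$ on $B(v,3R)$ and remove the vertices outside this ball that are now adjacent to an occupied vertex. The resulting independent set $\zeta'$ lies in $\mathcal{A}$ by Lemma \ref{Lloc} (ii). It differs from $\zeta$ in at most $de^{\epsilon T}$ vertices, all in $B(v,3R+1)$. Both the number of possible sets $\zeta\sd\zeta'$ and the ratio $\pi(\zeta)/\pi(\zeta')$ are thus at most $\exp(CTe^{\epsilon T})$. The probability in question is at most
$$d^R\exp\big(CTe^{\epsilon T}-(\beta-1)e^{2\epsilon T}\big),$$
which is less than $e^{-T}$ for large $T$.
\end{proof}

Next we show that the rings in a ball with a hole already exclude bad configurations, whatever happens in the hole and outside the ball. Monotone localization to balls is familiar from Mossel-Sly \cite{MS}, but the hole is essential for us. For $\Lambda\subseteq V$, let $Y^\pm$ be the processes that start from the configurations $V_\pm$ and use only the rings in $\Lambda$. Then
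\begin{equation}\label{sand}
Y_s^-\preceq X_s^\sigma\preceq Y_s^+\qquad\text{for all $\sigma$ and $s$}.
\end{equation}

\begin{Lem}\label{Lhole}
There are positive integers $a$ and $m$ such that the following holds for all large integers $T$. Let $v\in V$, $|S|\leq T^3$ and $\Lambda=B(v,aT)\setminus S$. Then
$$\Prob\big(Y^-_{mT}\preceq\sigma\preceq Y^+_{mT}\text{ for some $(T,v)$-bad }\sigma\big)\leq e^{-\epsilon T/2}.$$
\end{Lem}
\begin{proof}
Let $\Lambda^\pm$ be obtained from $\Lambda$ by deleting the neighbors of $V_\pm\setminus\Lambda$. Then $Y^\pm\cap\Lambda$ is the Glauber dynamics on $G[\Lambda^\pm]$. Let $\pi^\pm$ be its equilibrium. The initial relative entropy is at most $C|\Lambda|$. By Pinsker's inequality, the law at time $mT$ is within total variation distance $Cd^{aT}e^{-\rho mT/2}$ of $\pi^\pm$.

We compare both $\pi^+$ and $\pi^-$ with the model on $\Lambda^+\cap\Lambda^-$. To get there, we delete at most $d|S|$ neighbors of $S$, and then some vertices at distance $aT$ from $v$. Deleting a vertex is the same as conditioning it to be empty. By Theorem \ref{Tknown} (ii), each deletion of the first kind changes the marginals by at most $C$ in total. By Theorem \ref{Tknown} (i), the deletions of the second kind together change each marginal in $B(v,3R)$ by at most $Ce^{-c(aT-3R)}$. Since $Y^-\preceq Y^+$, the probability of a disagreement at a vertex is the difference of the marginals. Therefore
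$$\E|(Y^-_{mT}\sd Y^+_{mT})\cap B(v,3R)|\leq C|S|+Cd^{3R}\big(e^{-c(aT-3R)}+d^{aT}e^{-\rho mT/2}\big).$$
Choosing first $a$ and then $m$ large, we make the right side at most $CT^3$.

Start the full dynamics from an independent sample of $\pi$, and let $\zeta$ be its state at time $mT$. It has law $\pi$ and lies between $Y^-_{mT}$ and $Y^+_{mT}$. Any $\sigma$ between these two agrees with $\zeta$ outside $Y^-_{mT}\sd Y^+_{mT}$. By Markov's inequality and Lemma \ref{Lrob}, our probability is at most $CT^3e^{-\epsilon T}+e^{-T}\leq e^{-\epsilon T/2}$.
\end{proof}

The rate in Lemma \ref{Lhole} is far too small to compensate for the weight $e^{2dT}$. We therefore use many scales at once.

\begin{proof}[Proof of Theorem \ref{Tbip}]
Since $K_{s+t}\leq K_sK_t$ and $K_s\leq A_s$, it suffices to find one time $t$, depending only on $\Delta$ and $\lambda$, with $\|K_t\|\leq1/2$. Put
$$\delta:=\frac{\alpha}{32d},\qquad N:=e^2d,\qquad J:=\Big\lceil\frac{4m(2d+1)}{\epsilon\delta}\Big\rceil.$$
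Starting from $r_1=0$, we choose large integers $T_1,\dots,T_J$ and radii $r_2,\dots,r_{J+1}$ successively such that
$$(T_j^2+1)d^{r_j}\leq T_j^3,\qquad r_{j+1}=aT_j+T_j^2>r_j.$$
Let $t$ be a large common multiple of the $T_j$. We split the expectation $k_t(\sigma;v,u)=\E[\mathcal{W}_t;\xi_t=u]$ into three parts, and bound each by a matrix that does not depend on $\sigma$.

\textbf{Step 1: Fast paths.} The paths $\xi$ with more than $Nt$ jumps contribute at most $e^{dt}\sum_{i>Nt}(tA)^i/i!$. This matrix has norm at most $e^{2dt}(ed/N)^{Nt}\leq e^{-t}$.

\textbf{Step 2: All scales fail.} We condition on a path $\xi$ with at most $Nt$ jumps. Fix $j$ and write $T=T_j$. Call an index $i\in\{0,\dots,t/T-1\}$ \emph{regular} if $i\geq m$ and $\xi$ makes at most $T^2$ jumps in the window $((i-m)T,iT]$. Each jump lies in at most $m$ windows. So the number of irregular indices is at most $m+mNt/T^2\leq\delta t/T$.

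For regular $i$, let $\mathcal{B}_{j,i}$ be the event of Lemma \ref{Lhole} for the rings in this window, with center $\xi_{iT}$ and hole
$$S=\bigcup_{(i-m)T\leq s\leq iT}B(\xi_s,r_j).$$
We have $|S|\leq T^3$, so $\mathcal{B}_{j,i}$ has probability at most $e^{-\epsilon T/2}$. By \eqref{sand}, it occurs whenever $X_{iT}$ is $(T,\xi_{iT})$-bad.

We say that scale $j$ \emph{fails} if more than $\delta t/T$ of the events $\mathcal{B}_{j,i}$ occur. In that case at least $\delta t/(mT)$ of them have indices in one residue class modulo $m$. Events in one class use disjoint windows and are independent. Thus scale $j$ fails with probability at most
$$2^{t/T}e^{-\epsilon\delta t/(2m)}\leq e^{-\epsilon\delta t/(4m)}.$$

Now observe that $\mathcal{B}_{j,i}$ uses a ring at vertex $y$ and time $s$ only if
$$r_j<\dist(y,\xi_s)\leq aT_j+T_j^2=r_{j+1}.$$
These regions of space-time are disjoint for different $j$. Given $\xi$, the scales therefore fail independently, and all of them fail with probability at most $e^{-(2d+1)t}$. By \eqref{Wbar}, this case contributes at most $e^{-(2d+1)t}A_t$, which has norm at most $e^{-t}$.

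\textbf{Step 3: Some scale does not fail.} Suppose that scale $j$ does not fail, and let $T=T_j$. Then there is a set $\mathcal{I}$ of at most $2\delta t/T$ indices such that $X_{iT}$ is not $(T,\xi_{iT})$-bad for any $i\notin\mathcal{I}$. Fix $j$ and $\mathcal{I}$, and keep only this last condition. The weight is multiplicative, so the Markov property of $(X,\xi)$ at the times $iT$ bounds the contribution by the matrix product
$$H^{(0)}H^{(1)}\cdots H^{(t/T-1)},\qquad H^{(i)}=\begin{cases}A_T,&i\in\mathcal{I},\\H_T,&i\notin\mathcal{I}.\end{cases}$$
Its norm is at most $e^{-\alpha(1-2\delta)t/2}e^{4d\delta t}\leq e^{-\alpha t/4}$. For each $j$ there are at most $2^{t/T}\leq e^{\alpha t/8}$ sets $\mathcal{I}$.

Altogether $\|K_t\|\leq2e^{-t}+Je^{-\alpha t/8}$, which is at most $1/2$ for large $t$.
\end{proof}

\section{Estimates for the curvature on graphs with few short odd cycles}\label{S4}
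The curvature at a fixed time is essentially a local quantity. This allows us to leave the class of bipartite graphs, although the dynamics is then no longer monotone. By Theorem \ref{Tbip}, we can fix $T_0\geq1$ such that $\|K_{T_0}\|\leq1/4$ on all bipartite graphs. We then fix $R_0\geq2$ with $3d^{R_0}\theta(T_0,R_0)\leq1/4$, and put
$$g=g(\Delta,\lambda):=10R_0+1.$$

\begin{Def}
For an integer $z\geq0$, the class $\mathcal{C}_z$ consists of the graphs in which at most $z$ vertices lie on an odd cycle of length at most $g$.
\end{Def}

From now on $G\in\mathcal{C}_z$, and constants may also depend on $z$. Let $Z$ be the set of vertices $v$ for which $G[B(v,5R_0)]$ is not bipartite. Such a ball contains an edge whose ends are equidistant from $v$, and hence an odd cycle of length at most $g$. Therefore $|Z|\leq zd^{5R_0}$.

\begin{Lem}\label{Ltrans}
The matrix $\one\{v\notin Z\}K_{T_0}(v,u)$ has norm at most $1/2$.
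\end{Lem}
\begin{proof}
Write $\theta=\theta(T_0,R_0)$ and consider the column of $u$. By Lemma \ref{Lloc} (i), the entries with $v\notin B(u,R_0)$ sum to at most $\theta$. If $B(u,R_0)\subseteq Z$, we are done. Otherwise $G'=G[B(u,4R_0)]$ is bipartite. For $v\in B(u,R_0)$, the ball $B(v,3R_0)$ is the same in $G$ and in $G'$. Lemma \ref{Lloc} (ii) then gives $K_{T_0}(v,u)\leq K_{T_0}^{G'}(v,u)+2\theta$. So the column sum is at most $1/4+3d^{R_0}\theta\leq1/2$. For the row of $v\notin Z$ we argue in the same way with $G'=G[B(v,3R_0)]$.
\end{proof}

\begin{Thm}\label{Tcurv}
For every $G\in\mathcal{C}_z$ and all $\sigma,\sigma'\in\Omega$,
$$\E|X_t^\sigma\sd X_t^{\sigma'}|\leq Ce^{-ct}|\sigma\sd\sigma'|.$$
In particular, $\kappa[t]\geq1-Ce^{-ct}$.
\end{Thm}
\begin{proof}
Let $\varrho_j:=|X^\sigma_{jT_0}\sd X^{\sigma'}_{jT_0}|$. We join $\sigma$ to $\sigma'$ by a shortest path in $\Omega$, which changes each vertex at most once. Lemmas \ref{Lpath} and \ref{Ltrans} give
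$$\E\varrho_1\leq\varrho_0/2+C_0,\qquad C_0:=1+|Z|e^{2dT_0}.$$
If $\varrho_0\leq4C_0$, then $\varrho_1=0$ with probability at least some $c_0>0$. Indeed, it suffices that during $[0,1]$ each vertex of $\sigma\sd\sigma'$ rings exactly once, with a death, and that no other neighbor of this set rings.

Put $\Phi_j:=\varrho_j+b\one\{\varrho_j>0\}$ with $b=6C_0/c_0$. If $\varrho_0>4C_0$, then $\E\Phi_1\leq\Phi_0-\varrho_0/4$. If $0<\varrho_0\leq4C_0$, then $\E\Phi_1\leq3C_0+b(1-c_0)=b(1-c_0/2)$. In both cases $\E\Phi_1\leq(1-c)\Phi_0$. We iterate this, and use Lemma \ref{Lpath} and \eqref{crude} between multiples of $T_0$.
\end{proof}

\begin{Rmk}
As in \cite{BJL}, Ollivier's eigenvalue estimate applied to $P_t$ shows that the spectral gap is at least $-t^{-1}\log(1-\kappa[t])$. In view of the slow mixing proved in \cite{MWW}, the threshold $\lambda_c(\Delta)$ in Theorems \ref{Tbip} and \ref{Tcurv} cannot be replaced by any larger number.
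\end{Rmk}

Large sets of disagreements contract with high probability, and not only in the mean. This gives a Harnack inequality whose additive error has an arbitrarily large exponential rate.

\begin{Lem}\label{Lharn}
There is a constant $c_1>0$ with the following property. For every $N\geq1$ there is $C_N\geq1$ such that
$$P_\ell f(\sigma')\leq C_NP_\ell f(\sigma)+C_Ne^{-N\ell}$$
whenever $\ell\geq1$, $0\leq f\leq1$ and $|\sigma\sd\sigma'|\leq e^{c_1\ell}$.
\end{Lem}
\begin{proof}
We keep the notation $\varrho_j$. We claim that for every integer $k\geq2$ there is $M_k\geq1$ such that
\begin{equation}\label{mom}
\|\varrho_1\|_{L^k}\leq\tfrac34\varrho_0\qquad\text{if }\varrho_0>M_k.
\end{equation}
Let $v_1,\dots,v_{\varrho_0}$ be the distinct vertices changed along a shortest path from $\sigma$ to $\sigma'$. Let $\chi_i$ be the distance at time $T_0$ between the processes started from the two ends of the $i$-th edge. Then $\varrho_1\leq\sum_i\chi_i$ and $\sum_i\E\chi_i\leq\varrho_0/2+C_0$. Let $\chi_i'$ be the same distance computed in $G[B(v_i,3R)]$.

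Both $\chi_i$ and $\chi_i'$ are at most $d^{l_i}$, where $l_i$ is the maximal length of a chain starting at a neighbor of $v_i$. Since $\Prob(l_i\geq r)\leq(dT_0)^r/r!$, their moments are bounded independently of $R$. Moreover, $\chi_i=\chi_i'$ unless a chain of length $R$ starts in $B(v_i,4R)$. So we can choose $R$, depending on $k$, with $\|\chi_i-\chi_i'\|_{L^k}\leq1/16$. The $\chi'_i$ are bounded by $d^{3R}$, and two of them are independent if their centers are at distance more than $6R$. Hence $\varrho_0^{-1}\sum_i(\chi_i'-\E\chi_i')$ is bounded and has variance $O(1/\varrho_0)$. It therefore tends to $0$ in $L^k$ as $\varrho_0\to\infty$, uniformly in the graph and the configurations. This gives $\|\varrho_1\|_{L^k}\leq(1/2+1/8+o(1))\varrho_0$, and \eqref{mom} follows.

Let $\tau$ be the first $j$ with $\varrho_j\leq M_k$. By \eqref{mom} and the Markov property, $\Prob(\tau>j)\leq\varrho_0^k(3/4)^{kj}$. Take $c_1:=\log(4/3)/(2T_0)$ and $j=\lfloor(\ell-1)/T_0\rfloor$. Then $\Prob(\tau>j)\leq2^ke^{-c_1k\ell}$. On $\{\tau\leq j\}$, at least one unit of time remains after $\tau T_0$, and we apply Lemma \ref{Lratio} at most $M_k$ times. The strong Markov property yields
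$$P_\ell f(\sigma')\leq C^{M_k}P_\ell f(\sigma)+2^ke^{-c_1k\ell}.$$
It remains to choose $k\geq N/c_1$.
\end{proof}

\section{Estimates of the mixing window in terms of the curvature}
Curvature bounds control the supremum of a gradient. For cutoff we need to control its $L^2$ norm with respect to the law of the process. Thus we have to show that the final configuration carries little information about the weight $\mathcal{W}_t$.

Let $Q^\circ_t$ be the semigroup \eqref{FK} with $\xi$ killed on $Z$, and let $K^\circ_t$ be the corresponding matrix of maxima. By Lemma \ref{Ltrans}, $\|K^\circ_{T_0}\|\leq1/2$. Hence there are constants $C_2\geq1$ and $\gamma\in(0,1]$ with
\begin{equation}\label{killed}
\|K_t^\circ\|\leq C_2e^{-\gamma t}.
\end{equation}

\begin{Lem}\label{LL2}
There are nonnegative matrices $B_t$ with $\|B_t\|\leq Ce^{-ct}$ such that, for all $F\geq0$,
\begin{equation}\label{L2}
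Q_t^\circ F(\sigma,v)\leq\sum_uB_t(v,u)\big(P_t[F(\cdot,u)^2](\sigma)\big)^{1/2}.
\end{equation}
\end{Lem}
\begin{proof}
By \eqref{crude}, inequality \eqref{L2} holds with $A_t$ in place of $B_t$. By Minkowski's inequality, if it holds with $B_s$ and $B_t$ at times $s$ and $t$, then it holds with $B_sB_t$ at time $s+t$. So it suffices to achieve $\|B_t\|\leq1/2$ at one time $t$ that depends only on $\Delta,\lambda,z$.

We write $t=jT+\ell$, where
$$\ell:=\frac{\gamma t}{8d},\qquad R:=\Big\lfloor\frac{c_1\ell}{4\log d}\Big\rfloor.$$
Since $R\geq ct$ for large $t$ and $T\leq t/j$, we can fix the integer $j$ so large that $\theta(T,R)\leq e^{-6d^5t}$ for all large $t$. We also fix $N$ with $N\ell\geq6d^5t$.

\textbf{Step 1: One block.} Let $\mathcal{A}\subseteq\Omega$ and $h_s:=P_{\ell+s}\one_{\mathcal{A}}$. Given $v$, let $f(\zeta)$ be the maximum of $h_s$ over the independent sets that agree with $\zeta$ outside $B(v,4R)$. As $d^{4R}\leq e^{c_1\ell}$, Lemma \ref{Lharn} gives
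$$h_s\leq f\leq C_Nh_s+C_Ne^{-6d^5t}.$$
For a vector $y\geq0$ on $V$, let $h_sy$ denote the function $(\zeta,w)\mapsto h_s(\zeta)y(w)$. Applying Lemma \ref{Lloc} (iii) to $f$, we obtain
$$Q_T^\circ(h_sy)(\sigma,v)\leq C_N(K_T^\circ y)(v)\,h_{s+T}(\sigma)+Ce^{-6d^5t}\|y\|_\infty.$$

\textbf{Step 2: Iteration.} By \eqref{crude}, $Q^\circ_\ell(\one_{\mathcal{A}}\one_u)\leq h_0y$ with $y=A_\ell(\cdot,u)$, and $\|y\|_\infty\leq e^{2dt}$. We apply Step 1 $j$ times. Since $Q_T^\circ1\leq C_2$, and $j$ and $N$ are constants, the result is
\begin{equation}\label{weak}
Q_t^\circ(\one_{\mathcal{A}}\one_u)(\sigma,v)\leq H(v,u)P_t(\sigma,\mathcal{A})+Ce^{-4d^5t},\qquad H:=C_N^j(K_T^\circ)^jA_\ell.
\end{equation}
By \eqref{killed},
$$\|H\|\leq(C_NC_2)^je^{-\gamma(t-\ell)}e^{2d\ell}\leq Ce^{-\gamma t/4}.$$

\textbf{Step 3: Interpolation.} Fix $\sigma,v,u$ and let $\mu=P_t(\sigma,\cdot)$. Let $\psi$ be the density of the measure $\mathcal{A}\mapsto Q_t^\circ(\one_{\mathcal{A}}\one_u)(\sigma,v)$ with respect to $\mu$. Taking $\mathcal{A}=\{\psi>H(v,u)\}$ in \eqref{weak}, we get
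$$\mu\big[(\psi-H(v,u))_+\big]\leq Ce^{-4d^5t}.$$
On the other hand, $A^i(v,u)\leq d^{5i}d^{-4\dist(v,u)}$ for all $i$, so \eqref{crude} gives
$$\psi\leq A_t(v,u)\leq e^{2d^5t}d^{-4\dist(v,u)}.$$
Consequently
$$\|\psi\|_{L^2(\mu)}\leq B_t(v,u):=H(v,u)+Ce^{-d^5t}d^{-2\dist(v,u)}.$$
Now \eqref{L2} follows from the Cauchy-Schwarz inequality, and $\|B_t\|\leq1/2$ for large $t$.
\end{proof}

We put
$$\Gamma f(\sigma):=(Lf^2-2fLf)(\sigma)=p\sum_{v}D_vf(\sigma)^2+q\sum_{v\in\sigma}D_vf(\sigma-v)^2.$$
Lemma \ref{LL2} gives a Poincar\'e inequality for the law of the process, up to a small error that is caused by the odd cycles.

\begin{Lem}\label{Lpoin}
For every $\eta>0$ there is $C_\eta$ such that, for $\mu=\pi$ and for all $\mu=P_t(\sigma,\cdot)$ with $t\geq2$,
$$\Var_\mu(f)\leq C_\eta\,\mu[\Gamma f]+\eta\|f\|_\infty^2.$$
\end{Lem}
\begin{proof}
We may assume $\|f\|_\infty=1$. Theorem \ref{Tcurv} gives $|D_wP_sf|\leq Ce^{-cs}$ for all $w$. In \eqref{comm} we treat the terms with $w\in Z$ as a source. Duhamel's formula then gives
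$$|D_vP_sf|\leq Q_s^\circ|Df|(\cdot,v)+b_s(v),$$
where
$$b_s(v):=Ce^{-cs}\one\{v\in Z\}+C\int_0^se^{-cr}\sum_{w\in Z}(K^\circ_{s-r}A)(v,w)\,dr.$$
By \eqref{killed} and the bound on $|Z|$, we have $\sum_vb_s(v)\leq Ce^{-cs}$.

Let $s\geq1$. We apply Lemma \ref{LL2} at $(\zeta,v)$ if $v$ is free in $\zeta$, and at $(\zeta-v,v)$ if $v\in\zeta$. In the second case, Lemma \ref{Lratio} allows us to replace $P_s(\zeta-v,\cdot)$ by $CP_s(\zeta,\cdot)$. Summing the squares over $v$, we get
\begin{equation}\label{grad1}
\Gamma P_sf\leq Ce^{-cs}(P_s\Gamma f+1),\qquad s\geq1.
\end{equation}
The same argument with \eqref{dom} and \eqref{crude} gives
\begin{equation}\label{grad2}
\Gamma P_sf\leq Ce^{4ds}P_s\Gamma f,\qquad s\geq1.
\end{equation}

Now let $\mu_t=P_t(\sigma,\cdot)$ with $t\geq2$, and let $s\leq1$. By Lemma \ref{Lratio} and reversibility, $\mu_{t-s}(\zeta+v)\leq C\mu_{t-s}(\zeta)$. Using \eqref{dom} and \eqref{crude} again, we find
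\begin{equation}\label{grad3}
\mu_{t-s}[\Gamma P_sf]\leq C\mu_{t-s}\Big[\sum_v(D_vP_sf)^2\Big]\leq C\mu_t[\Gamma f].
\end{equation}
Finally, we have the identity
$$\Var_{\mu_t}(f)=\int_0^t\mu_{t-s}[\Gamma P_sf]\,ds.$$
We use \eqref{grad3} for $s\leq1$, \eqref{grad2} for $1\leq s\leq s_0$, and \eqref{grad1} for $s\geq s_0$. This gives
$$\Var_{\mu_t}(f)\leq Ce^{4ds_0}\mu_t[\Gamma f]+Ce^{-cs_0},$$
and we choose $s_0$ large. The case $\mu=\pi$ follows by letting $t\to\infty$.
\end{proof}

We can now prove our main result. Pedrotti-Salez \cite{PS} showed that a Poincar\'e inequality along the flow bounds the mixing window, by using a $\chi^2$-divergence with a moving reference measure. We use their idea in a form that involves only bounded functions, so that the error term in Lemma \ref{Lpoin} is harmless.

\begin{Thm}\label{Tcut}
Let $\Delta\geq3$, $0<\lambda<\lambda_c(\Delta)$, $z\geq0$ and $\varepsilon\in(0,1/2)$. There is $C=C(\Delta,\lambda,z,\varepsilon)$ such that for every $G\in\mathcal{C}_z$ and every initial state $\sigma$,
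$$t_\sigma(\varepsilon)-t_\sigma(1-\varepsilon)\leq C.$$
Consequently $\tmix(\varepsilon)-\tmix(1-\varepsilon)\leq C$.
\end{Thm}
\begin{proof}
Let $\mu_t=P_t(\sigma,\cdot)$ and put
$$\nu_t:=\frac{\mu_t+\pi}{2},\qquad f_t:=\frac{\mu_t-\pi}{\mu_t+\pi},\qquad\Psi(t):=\nu_t[f_t^2].$$
Then $|f_t|\leq1$ and $\|\mu_t-\pi\|_{TV}=\nu_t[|f_t|]$. Hence
\begin{equation}\label{tv}
\Psi(t)\leq\|\mu_t-\pi\|_{TV}\leq\Psi(t)^{1/2}.
\end{equation}
Both $\nu_t$ and $f_t\nu_t$ solve the forward equation, so
$$\Psi'(t)=\nu_t[2f_tLf_t-Lf_t^2]=-\nu_t[\Gamma f_t].$$
Moreover, $\mu_t[f_t]=\Psi$ and $\pi[f_t]=-\Psi$. The average of $\Var_{\mu_t}(f_t)$ and $\Var_\pi(f_t)$ therefore equals $\Psi(1-\Psi)$. Lemma \ref{Lpoin} with $\eta=\varepsilon^2/4$ gives
$$\Psi(1-\Psi)\leq-C_\eta\Psi'+\varepsilon^2/4,\qquad t\geq2.$$
As long as $\varepsilon^2\leq\Psi\leq1-\varepsilon$, the left side is at least $\varepsilon^2/2$, and so $\Psi'\leq-\varepsilon^2/(4C_\eta)$. By \eqref{tv}, $\Psi\leq1-\varepsilon$ from time $t_\sigma(1-\varepsilon)$ on. After an additional time $2+4C_\eta/\varepsilon^2$ we thus have $\Psi\leq\varepsilon^2$, and then $\|\mu_t-\pi\|_{TV}\leq\varepsilon$. The last assertion follows by maximizing over $\sigma$.
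\end{proof}

\begin{Cor}
Let $\Delta\geq3$ and $0<\lambda<\lambda_c(\Delta)$, and let $G_n$ have $n$ vertices and maximum degree at most $\Delta$.
\begin{itemize}
\item[(i)] If the $G_n$ are bipartite, or more generally have no odd cycle of length at most $g(\Delta,\lambda)$, then the Glauber dynamics has cutoff with a bounded window.
\item[(ii)] If $G_n$ is a uniformly random $\Delta$-regular graph, then for every $\varepsilon\in(0,1/2)$ the window $\tmix(\varepsilon)-\tmix(1-\varepsilon)$ is bounded in probability, and $\tmix(1-\varepsilon)/\tmix(\varepsilon)\to1$ in probability.
\end{itemize}
\end{Cor}
\begin{proof}
By Hayes-Sinclair \cite{HS}, the mixing time of the continuous-time dynamics on a graph of bounded degree is at least $c\log n$ for large $n$. So (i) follows from Theorem \ref{Tcut} with $z=0$. In a random regular graph, the numbers of cycles of lengths $3,\dots,g$ converge in law to Poisson variables, see Bollob\'as \cite{Bo}. Hence $\liminf_n\Prob(G_n\in\mathcal{C}_z)\to1$ as $z\to\infty$, which gives (ii).
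\end{proof}

\begin{Rmk}
The discrete-time Glauber dynamics stays in place with probability at least $\min\{p,q\}$. For such lazy chains with diverging mixing times, cutoff in discrete time is equivalent to cutoff in continuous time, by Chen--Saloff-Coste \cite{CS}. So the discrete-time dynamics has cutoff on the same graphs.
\end{Rmk}

\begin{thebibliography}{99}

\bibitem{ALO} N. Anari, K. Liu and S. Oveis Gharan, \emph{Spectral independence in high-dimensional expanders and applications to the hardcore model}, Proc. 61st IEEE FOCS, 2020.

\bibitem{BJL} F. Bauer, J. Jost and S. Liu, \emph{Ollivier-Ricci curvature and the spectrum of the normalized graph Laplace operator}, Math. Res. Lett. 19 (2012).

\bibitem{Bo} B. Bollob\'as, \emph{A probabilistic proof of an asymptotic formula for the number of labelled regular graphs}, European J. Combin. 1 (1980).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

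\bibitem{BD} R. Bubley and M. Dyer, \emph{Path coupling: a technique for proving rapid mixing in Markov chains}, Proc. 38th IEEE FOCS, 1997.

\bibitem{CS} G.-Y. Chen and L. Saloff-Coste, \emph{Comparison of cutoffs between lazy walks and Markovian semigroups}, J. Appl. Probab. 50 (2013).

\bibitem{CLV1} Z. Chen, K. Liu and E. Vigoda, \emph{Rapid mixing of Glauber dynamics up to uniqueness via contraction}, SIAM J. Comput. 52 (2023).

\bibitem{CLV2} Z. Chen, K. Liu and E. Vigoda, \emph{Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion}, Proc. 53rd ACM STOC, 2021.

\bibitem{DS} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. 6 (1996).

\bibitem{EHSVY} C. Efthymiou, T. P. Hayes, D. \v{S}tefankovi\v{c}, E. Vigoda and Y. Yin, \emph{Convergence of MCMC and loopy BP in the tree uniqueness region for the hard-core model}, SIAM J. Comput. 48 (2019).

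\bibitem{GJM} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller, \emph{A simple proof of rapid mixing on random regular graphs beyond uniqueness}, arXiv:2606.27545.

\bibitem{HS} T. P. Hayes and A. Sinclair, \emph{A general lower bound for mixing of single-site dynamics on graphs}, Ann. Appl. Probab. 17 (2007).

\bibitem{HSj} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Statist. Phys. 74 (1994).

\bibitem{LLP} D. A. Levin, M. J. Luczak and Y. Peres, \emph{Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability}, Probab. Theory Related Fields 146 (2010).

\bibitem{LS1} E. Lubetzky and A. Sly, \emph{Cutoff for the Ising model on the lattice}, Invent. Math. 191 (2013).

\bibitem{LS2} E. Lubetzky and A. Sly, \emph{Cutoff for general spin systems with arbitrary boundary conditions}, Comm. Pure Appl. Math. 67 (2014).

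\bibitem{LS3} E. Lubetzky and A. Sly, \emph{Universality of cutoff for the Ising model}, Ann. Probab. 45 (2017).

\bibitem{MS} E. Mossel and A. Sly, \emph{Exact thresholds for Ising-Gibbs samplers on general graphs}, Ann. Probab. 41 (2013).

\bibitem{MWW} E. Mossel, D. Weitz and N. Wormald, \emph{On the hardness of sampling independent sets beyond the tree threshold}, Probab. Theory Related Fields 143 (2009).

\bibitem{Oll} Y. Ollivier, \emph{Ricci curvature of Markov chains on metric spaces}, J. Funct. Anal. 256 (2009).

\bibitem{Pe} F. Pedrotti, \emph{Contractive coupling rates and curvature lower bounds for Markov chains}, Ann. Appl. Probab. 35 (2025).

\bibitem{PS} F. Pedrotti and J. Salez, \emph{The local product condition implies cutoff}, arXiv:2607.05345.

\bibitem{Sa} J. Salez, \emph{Cutoff for non-negatively curved Markov chains}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Si} B. Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. 77 (1980).

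\bibitem{W} D. Weitz, \emph{Counting independent sets up to the tree threshold}, Proc. 38th ACM STOC, 2006.

\end{thebibliography}

\end{document}
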